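\documentclass[10pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\p}{\partial}
\newcommand{\bc}{\bar\chi}
\newcommand{\bs}{\bar\sigma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title{\textbf{Zero Surface Tension Limit and Weak--Strong Uniqueness for Finite-Energy Solutions of Free-Boundary Incompressible Magnetohydrodynamics}}
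\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that smooth solutions of the free-boundary incompressible ideal MHD and Euler equations are stable, and hence unique, among all solutions of finite energy. These may splash, form droplets, and be surrounded by a turbulent gas. Without surface tension we assume the Rayleigh--Taylor sign condition and positivity of the total pressure. Both hold automatically for irrotational gravity waves over a flat bottom. Every global weak solution of the viscous two-phase problem then converges to the ideal solution as the surface tension, the viscosity and the gas density tend to zero, in any order and at an explicit rate. With surface tension $\sigma>0$ no sign condition is needed. Under the Rayleigh--Taylor condition alone, stability is uniform in $\sigma$ for perturbations of energy below $c\sigma^d$ in dimension $d$. Cavitating solutions show that this threshold is sharp.
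\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $d\in\{2,3\}$, and let the container $\OO$ be a smooth bounded connected domain in $\R^{d-k}\times\T^k$ for some $0\le k\le d$. An ideal conducting fluid of unit density occupying $\Omega_t\subset\OO$ obeys
\begin{equation}\label{MHD}
\begin{cases}
D_tv-b\cdot\nabla b+\nabla P=-\nabla G,\\
D_tb-b\cdot\nabla v=0,\\
\dive v=\dive b=0
\end{cases}\qquad\text{in }\Omega_t .
\end{equation}
On the free surface $\Gamma_t=\p\Omega_t\cap\OO$ one imposes
\begin{equation}\label{BC}
\Gamma_t\text{ moves with }v,\qquad b\cdot\nu=0,\qquad P=\sigma\kappa .
\end{equation}
Here $D_t=\p_t+v\cdot\nabla$, and $v,b,P$ are the velocity, the magnetic field and the total pressure. The outer unit normal is $\nu$, the mean curvature is $\kappa=\dive_\Gamma\nu$, and $\sigma\geq0$ is the surface tension. The potential $G\in C^2(\overline\OO)$ is given; it may be zero or describe gravity. Where the fluid touches the wall $\p\OO$, both $v$ and $b$ are tangent to it. When $\sigma=0$, the local theory rests on the Rayleigh--Taylor sign condition
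\begin{equation}\label{RT}
-\p_\nu P\ge c_0>0\qquad\text{on }\Gamma_t .
\end{equation}

The problem with $\sigma=0$ neglects three effects that are present in a real liquid: capillarity, viscosity, and the surrounding gas. Gu, Luo and Zhang \cite{GLZ22} justified the neglect of the first, by bounding high Sobolev norms uniformly in $\sigma$. Such bounds cannot be expected in all regimes once the gas is included, because the interface is then subject to the Kelvin--Helmholtz instability. The bound that survives for all values of the parameters is the energy inequality. The purpose of this paper is to show that the energy inequality is enough.

We first recall the local theory. For $b=0$ it goes back to Wu \cite{Wu} in the irrotational case. For MHD with $\sigma=0$, Hao--Luo \cite{HL} proved a priori estimates and Gu--Wang \cite{GW} constructed solutions. Ifrim--Pineau--Tataru--Taylor \cite{IPTT1,IPTT2} reached the sharp Sobolev exponent; see also Hao--Yang \cite{HY}. For $\sigma>0$ we refer to \cite{GLZ24,LX,LY}. Smooth interfaces can intersect themselves in finite time \cite{CCFGG,LY}, so a theory for all times has to admit rough solutions.

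The three limits have been studied for smooth solutions. The limit $\sigma\to0$ is treated in \cite{AM,GLZ22,LX}. The inviscid limit of one-phase flows is due to Masmoudi--Rousset \cite{MR}, and it was extended to capillary flows and to MHD in \cite{EL,WX,Lee}. The limit of small gas density was obtained for inviscid fluids by Cheng--Coutand--Shkoller \cite{CCS} at fixed $\sigma$. Pusateri \cite{Pu} and Lannes \cite{La} allow $\sigma$ to be small, provided it is large enough relative to the gas density to suppress the Kelvin--Helmholtz instability.

Global weak solutions of viscous two-phase flows were constructed by Lions \cite{Lions} without surface tension and by Abels \cite{Abels} with it. Fischer--Hensel \cite{FH} proved weak--strong uniqueness for two viscous fluids with surface tension, and their proof needs the viscosity. We know of no earlier weak--strong uniqueness theorem for \eqref{MHD}--\eqref{BC}, even when $b=0$. Nor do we know of a derivation of these equations from weak solutions of a two-phase model.

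\subsection{Reformulation for finite-energy solutions}
We compare two kinds of solutions. The surface tension of the first kind is denoted by $\bs$. Let $\bc$ be the indicator function of $\Omega_t$, and let $s(t,x)$ be the signed distance to $\Gamma_t$, positive outside $\Omega_t$.

\begin{defn}\label{def reg}
A solution of \eqref{MHD}--\eqref{BC} on $[0,T]$ is \emph{regular with bound $K$} if the following holds with $r_0=1/K$.
\begin{enumerate}
\item We have $\operatorname{dist}(\Gamma_t,\p\OO)>r_0$, and the $C^4_{t,x}$ norm of $s$ on $\{|s|\le r_0\}$ is at most $K$.
\item The functions $v,b,P$ extend to $[0,T]\times\overline\OO$ with $C^2_{t,x}$ norms at most $K$. The extension of $v$ is divergence free and tangent to $\p\OO$.
\end{enumerate}
\end{defn}

A sufficiently smooth solution is regular as long as $\Gamma_t$ is embedded and stays off the wall, provided $\OO\setminus\overline\Omega_t$ is connected. Indeed, extend $v$ smoothly so that it vanishes near the dry part of the wall. In the exterior region the divergence of this extension has mean zero and vanishes to high order at the boundary, so Bogovskii's operator removes it. To keep the regularity in time, apply that operator on the initial exterior region and transport the result by the Piola transform. The extensions satisfy no equation outside $\Omega_t$.

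The second kind of solution describes a liquid $\{\chi=1\}$ of density $1$ and a gas $\{\chi=0\}$ of density $\delta$. The velocity is $u$, and the field $B$ is frozen into the liquid. We put
\[
\rho=\chi+\delta(1-\chi).
\]
The Newtonian stress is $S=\mu(\chi)(\nabla u+\nabla u^\top)$, where $0\le\mu(\chi)\le\mu$. It dissipates energy at a rate at least $|S|^2/2\mu$, and this is the only property of $S$ that we keep. The walls are free-slip. We write $(a\otimes a'):\nabla\varphi=a\cdot(a'\cdot\nabla\varphi)$, and integrals with no domain are taken over $\OO$.

\begin{defn}\label{def weak}
Let $\sigma,\mu,\delta\in[0,1]$. The data are $u_0,B_0\in L^2(\OO)$ and an indicator function $\chi_0$, of finite perimeter if $\sigma>0$. We require $B_0=\chi_0B_0$ and $\int B_0\cdot\nabla\psi=0$ for all $\psi$. A \emph{finite-energy solution} on $[0,T]$ consists of:
\begin{itemize}
\item an indicator function $\chi\in C_tL^1$, and fields $u,B$ with $\sqrt\rho\,u,\,B\in L^\infty_tL^2$ and $B=\chi B$;
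\item a stress $S\in L^2_{t,x}$, which is zero if $\mu=0$;
\item matrix-valued defect measures $R_t,R'_t$ on $\overline\OO$, each of total variation at most $2\DD(t)$, where $\DD\geq0$;
\item if $\sigma>0$, nonnegative measures $\VV_t$ on $\overline\OO\times\Sp$ (oriented varifolds) with
\begin{equation}\label{compat}
\int\varphi(x)\cdot n\,d\VV_t(x,n)=\int\chi\dive\varphi\qquad\text{for }\varphi\in C^1_c(\OO).
\end{equation}
\end{itemize}
The measures depend weak-$*$ measurably on $t$. For all Lipschitz $\psi$ and all $C^2$ fields $\varphi$ we require
\begin{gather}
\int\chi\psi\Big|_0^t=\int_0^t\!\!\int\chi(\p_t\psi+u\cdot\nabla\psi),\qquad \delta\int u\cdot\nabla\psi=0,\qquad\int B\cdot\nabla\psi=0,\label{mass}\\
\int B\cdot\varphi\Big|_0^t=\int_0^t\Big(\int B\cdot\p_t\varphi+(B\otimes u-u\otimes B):\nabla\varphi+\int\nabla\varphi:dR'\Big).\label{ind}
\end{gather}
If in addition $\varphi$ is divergence free and tangent to $\p\OO$, we require
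\begin{equation}\label{mom}
\begin{aligned}
\int\rho u\cdot\varphi\Big|_0^t=\int_0^t\Big(&\int\rho u\cdot\p_t\varphi+(\rho u\otimes u-B\otimes B-S):\nabla\varphi-\rho\nabla G\cdot\varphi\\
&+\int\nabla\varphi:dR-\sigma\int(I-n\otimes n):\nabla\varphi\,d\VV\Big).
\end{aligned}
\end{equation}
Finally, we require the energy inequality
\begin{equation}\label{energy}
\Big[\int\Big(\frac{\rho|u|^2+|B|^2}2+\rho G\Big)+\sigma\int d\VV+\DD\Big]_0^t+\int_0^t\!\!\int\frac{|S|^2}{2\mu}\le0 .
\end{equation}
The first identity in \eqref{mass} holds for every $t$, and the other relations hold for almost every $t$. At $t=0$ we use the data, the varifold of the reduced boundary of $\{\chi_0=1\}$, and $\DD(0)=0$. Terms containing $\VV$ are omitted if $\sigma=0$, and terms containing $S$ are omitted if $\mu=0$.
\end{defn}

Classical solutions of \eqref{MHD}--\eqref{BC} belong to this class, with $\mu=\delta=0$. So do viscous one-phase flows, inviscid vortex sheets, and weak solutions of the type constructed in \cite{Lions,Abels}. For these $R=R'=0$. The class puts no restriction on the topology of the interface.

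\subsection{The main results}
Let $\omega=\min(|s|,r_0)$. When $\bs=0$ we shall use the condition
\begin{equation}\label{pos}
P\ge c_0\,\omega\qquad\text{in }\Omega_t,\quad 0\le t\le T .
\end{equation}
A regular solution satisfies it, for some $c_0>0$, exactly when \eqref{RT} holds and $P>0$ on $\overline\Omega_t\setminus\Gamma_t$.

\begin{thm}\label{main converge}
Let $(\Omega_t,v,b,P)$ be a regular solution on $[0,T]$ with bound $K$ and $\bs=0$, satisfying \eqref{pos}. Let $\sigma,\mu,\delta\in[0,1]$ be arbitrary. Consider any finite-energy solution with
\[
\chi_0=\bc(0),\qquad (u_0,B_0)=(v,b)(0)\ \text{ in }\Omega_0,\qquad\|u_0\|_{L^2}\le K .
\]
Then, for almost every $t\in[0,T]$,
\begin{equation}\label{rate}
\|\chi-\bc\|_{L^1}^2+\|\chi(u-v)\|_{L^2}^2+\|\chi(B-b)\|_{L^2}^2+\frac1\mu\int_0^t\!\!\int|S|^2\le C(\sigma^2+\mu+\delta).
\end{equation}
The constant $C$ depends only on $K,c_0,T,\OO$ and $G$.
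\end{thm}

No relation between $\sigma,\mu,\delta$ is imposed, and $T$ need not be small. The last term on the left shows that there is no anomalous dissipation.

Theorem \ref{main converge} follows from a stability estimate, which also covers $\bs>0$. Fix a smooth even function $\zeta_0$ supported in $(-1,1)$, with $\zeta_0(0)=1$ and $0\le\zeta_0(z)\le1-z^2$ for $|z|\leq 1$. Extend the normal by
\[
\xi=\zeta(s)\nabla s,\qquad\zeta(s)=\zeta_0(s/r_0).
\]
The relative energy is
\begin{equation}\label{E}
E=\KK+\sigma\TT+\DD+W,
\end{equation}
where
\[
\KK=\frac12\int\big(\rho|u-v|^2+\chi|B-b|^2\big),\qquad
\TT=\int(1-n\cdot\xi)\,d\VV_t,\qquad W=\int|\chi-\bc|\,\omega .
\]

\begin{thm}\label{main energy}
Consider a regular solution on $[0,T]$ with bound $K$ and surface tension $\bs$, and a finite-energy solution with parameters $\sigma,\mu,\delta$. Put
\[
A=E(0)+(\sigma-\bs)^2+\mu+\delta .
\]
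Then
\begin{equation}\label{stab}
\operatorname*{ess\,sup}_{[0,T]}E+\frac1\mu\int_0^T\!\!\int|S|^2\le CA
\end{equation}
in each of the following cases.
\begin{enumerate}
\item[(i)] $\bs=0$ and \eqref{pos} holds.
\item[(ii)] $\bs=\sigma>0$. No sign condition is assumed.
\item[(iii)] $0<\bs=\sigma\le c$, the sign condition \eqref{RT} holds on $[0,T]$, and $A\le c\,\sigma^d$.
\end{enumerate}
In (i) and (iii) the positive constants $C$ and $c$ depend only on $K,c_0,T,\OO,G$. In (ii), $C$ depends only on $K,\sigma,T,\OO,G$.
\end{thm}

\begin{cor}[Weak--strong uniqueness]\label{unique}
Let a regular solution have $\bs>0$, or have $\bs=0$ and satisfy \eqref{pos}. Every finite-energy solution with $\sigma=\bs$, $\mu=\delta=0$ and the same data coincides with it on $[0,T]$, and its defect measures vanish.
\end{cor}

The solutions to which these results apply exist for all time.

\begin{thm}\label{exist}
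Let $\sigma\in(0,1]$ and $\delta,\mu(0),\mu(1)\in[0,1]$, and put $\mu=\max(\mu(0),\mu(1))$. For any data as in Definition \ref{def weak} there is a finite-energy solution on $[0,\infty)$. If $\delta,\mu(0),\mu(1)$ are positive, it satisfies $u\in L^2_{\rm loc}H^1$ and $S=\mu(\chi)(\nabla u+\nabla u^\top)$.
\end{thm}

In particular, the ideal problem with surface tension has global generalized solutions, and they agree with the classical solution while the latter is regular. Our last result shows that the additional hypotheses in (i) and (iii) are needed.

\begin{thm}\label{sharp}
For $d=2,3$ there are $\OO$, $G$, $T>0$ and steady regular solutions, one for each $\sigma\in[0,1]$, with the following properties. They satisfy \eqref{RT}, with $K$ and $c_0$ independent of $\sigma$, and:
\begin{enumerate}
\item[(a)] For $\sigma=0$ there is a second finite-energy solution with the same data and $\mu=\delta=0$. It conserves energy and is a classical solution for $0<t\le T$.
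\item[(b)] For every small $\sigma>0$ there is a classical solution with $E(0)\le C\sigma^d$ and $E(T)\ge1/C$.
\end{enumerate}
One can take $G=0$ in (a), and also in (b) if $d=2$.
\end{thm}

\begin{rmk}
Liu--Xin \cite{LX} bound the classical solutions uniformly in $\sigma$ at arbitrarily high order, for smooth data on simply connected domains satisfying \eqref{RT}. Whenever such bounds hold, case (iii) shows that all finite-energy solutions with these data have the same limit as the classical ones when $\sigma\to0$, provided $\mu+\delta\ll\sigma^d$. This requires no positivity of $P$. Theorem \ref{sharp} shows that the power $\sigma^d$ is optimal for $E(0)$. We do not claim that it is optimal for $\mu$ or $\delta$.
\end{rmk}

\begin{rmk}
As in \cite{GLZ22}, there is no magnetic field outside the liquid. We do not treat resistivity, no-slip walls, or a regular interface that meets the wall. Convergence is obtained in the energy norm only. The solutions of Theorem \ref{exist} may carry defect measures, and \eqref{mom} does not force the pressure to vanish in enclosed cavities. This latitude weakens Theorem \ref{exist}, but it strengthens the stability results.
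\end{rmk}

\subsection{Key new difficulties and comparison with the existing literature}
\subsubsection{The relative energy of a discontinuous solution}
The relative energy method is due to Dafermos and DiPerna. For the Euler equations without free boundary it gives weak--strong uniqueness of Lipschitz solutions, also in classes with defect measures \cite{Lions,BDS}. It fails for vortex sheets, which are not unique among admissible weak solutions \cite{Sz}. In our problem $\bc v$ and $\bc b$ jump across $\Gamma_t$, and the weak solution has no traces there.

The closest earlier result is the distance functional of \cite{IPTT1,IPTT2}. It measures the distance between two interfaces by a surface integral of the squared pressure difference, and it needs both solutions to be Lipschitz with $C^{1,1/2}$ boundaries. We use instead a volume integral of the pressure of the regular solution alone. This asks for no regularity of the other solution.

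\subsubsection{Surface tension without viscosity}
The functional $\TT$, the weighted volume $W$ and the computation in Lemma \ref{geometric} are taken from Fischer--Hensel \cite{FH}. So is the idea of describing a rough interface by a height function. In \cite{FH} the terms that are linear in $u-v$ are absorbed by the viscous dissipation. Here there may be no dissipation, and $u$ is not controlled at all where $\rho=0$. We replace dissipation by an exact identity for the linear terms, together with an interpolation inequality for sets of finite perimeter (Proposition \ref{interp}).

\subsubsection{Application to other free-boundary fluid models}
Taking $b=B=0$ gives the same theorems for the Euler equations. Consider irrotational gravity waves, with $\OO=\T^{d-1}\times(0,L)$, $G=gx_d$, $g>0$, and the liquid resting on $\{x_d=0\}$. Then $\Delta P=-|\nabla v|^2\le0$ in $\Omega_t$, and $\p_dP=-g<0$ on the bottom. The maximum principle and Hopf's lemma give \eqref{pos}. Hence \emph{every} regular gravity wave is the limit of the global weak solutions of the air--water Navier--Stokes equations with its data.

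\section{Strategy of the proof and some auxiliary results}
Constants depend on $K,T,\OO,G$. Further dependence is shown by subscripts or stated. We write $U=u-v$ and $Z=B-b$.

\subsection{Proof of Theorem \ref{main energy}: An overview}
\subsubsection{The pressure as a potential energy}
We test the weak solution with the extensions of $v$ and $b$. All the resulting terms are quadratic or small, except for
\[
\int\chi\,U\cdot\nabla\Pi,\qquad\text{where }\ \Pi:=P-\bs\dive\xi .
\]
This term is linear in $U$, and we do not estimate it. By the transport equation for $\chi$, it equals $\frac d{dt}\int(\chi-\bc)\Pi$ up to an error involving $D_t\Pi$. Since $\Pi$ vanishes on $\Gamma_t$, so does $D_t\Pi$, and the error is $O(W)$. Thus $\int(\bc-\chi)\Pi$ acts as a potential energy.

\subsubsection{Three ways to control the potential energy}
Under \eqref{pos} this potential energy is comparable to $W$. Under \eqref{RT} alone it is positive near $\Gamma_t$, but a cavity of radius $\ell$ in the bulk may contribute $-\ell^d$. Surface tension adds $\sigma\ell^{d-1}$, which dominates for $\ell\ll\sigma$. This explains the threshold $\sigma^d$. With no sign condition, we bound $W$ by a small multiple of $\TT$ plus the square of a weak norm of $\chi-\bc$. The kinetic energy controls the growth of that weak norm.

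\subsection{The auxiliary results}
We often use that a bounded Lipschitz function vanishing on $\Gamma_t$ is $O(\omega)$.

\subsubsection{Geometric identities}
\begin{lem}\label{geometric}
We have $D_t\dive\xi=\dive(D_t\xi-\xi\cdot\nabla v)$. For every unit vector $n$,
\begin{gather}
|n-\xi|^2+\omega^2+(1-|\xi|^2)\le C(1-n\cdot\xi),\label{tilt}\\
\big|n\cdot(D_t\xi-\xi\cdot\nabla v)+n\cdot(n\cdot\nabla v)\big|\le C(1-n\cdot\xi).\label{Q}
\end{gather}
\end{lem}
\begin{proof}
The identity follows from $\dive v=0$. The bound \eqref{tilt} follows from $1-n\cdot\xi\ge1-|\xi|\ge\omega^2/r_0^2$ and $|n-\xi|^2\le2(1-n\cdot\xi)$.

Let $e=n-\xi$, and let $F$ be the vector with components $F_i=D_t\xi_i+\p_iv\cdot\xi$. The expression in \eqref{Q} equals
\[
e\cdot(e\cdot\nabla v)+e\cdot F+\xi\cdot D_t\xi .
\]
Since $\Gamma_t$ moves with $v$, the function $D_ts$ vanishes on $\Gamma_t$. Hence $\xi\cdot D_t\xi=\zeta\zeta'(s)D_ts=O(\omega^2)$. On $\Gamma_t$ we also have $F=\nabla D_ts$, which is parallel to $\xi$. Therefore $F=(F\cdot\xi)\xi+O(\omega)$ everywhere. Finally, $e\cdot\xi=(1-|\xi|^2)-(1-n\cdot\xi)$. Now \eqref{Q} follows from \eqref{tilt}.
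\end{proof}

\subsubsection{Sobolev inequalities}
For $0<r\le r_0$, let $M_r=\int_{\{|s|\ge r\}}|\chi-\bc|$.

\begin{lem}\label{sobolev}
We have $\|\chi-\bc\|_{L^1}^2\le CW$. If \eqref{compat} holds, then
\begin{equation}\label{far}
M_r\le C_rW^{1/d}(\TT+W).
\end{equation}
\end{lem}
\begin{proof}
Clearly $M_r\le W/r$, so $\|\chi-\bc\|_{L^1}\le Cr+W/r$. The choice $r=\min(r_0,\sqrt W)$ gives the first claim.

Let $\theta$ be a cutoff equal to $0$ for $|s|\le r/2$ and to $1$ for $|s|\ge r$. By \eqref{compat} and \eqref{tilt},
\[
\int\theta\,d|\nabla\chi|\le\int\theta\,d\VV\le C_r\TT .
\]
The embedding $BV(\OO)\subset L^{d/(d-1)}$, applied to $\theta(\chi-\bc)$, gives $M_r^{(d-1)/d}\le C_r(\TT+W)$. Multiply this by $M_r^{1/d}\le(W/r)^{1/d}$.
\end{proof}

\section{Estimates for the relative energy}\label{sect rel}
Let $\HH=\KK+\sigma\TT+\DD$, so that $E=\HH+W$. This section uses no sign condition.

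\begin{prop}\label{master}
For almost every $t\in[0,T]$,
\begin{equation}\label{mast}
\HH(t)+\int(\bc-\chi)\Pi\,(t)+\int_0^t\!\!\int\frac{|S|^2}{4\mu}\le CA+C\int_0^tE .
\end{equation}
\end{prop}

Expanding the squares and using \eqref{compat}, we have
\[
\HH=\Big[\int\frac{\rho|u|^2+|B|^2}2+\sigma\int d\VV+\DD\Big]-\int(\rho u\cdot v+B\cdot b)+\int\frac{\rho|v|^2+\chi|b|^2}2-\sigma\int\chi\dive\xi .
\]
By \eqref{mass}, the density $\rho=\delta+(1-\delta)\chi$ satisfies the same transport identity as $\chi$. We apply \eqref{energy} to the bracket. We then use \eqref{mom} with $\varphi=v$ and \eqref{ind} with $\varphi=b$. For the remaining terms we use the transport identities with $\psi=G$, $|v|^2/2$, $|b|^2/2$ and $\dive\xi$. The result is
\begin{equation}\label{IJ}
\HH(t)+\int_0^t\!\!\int\frac{|S|^2}{2\mu}\le\HH(0)+\int_0^t(I+J),
\end{equation}
where
\begin{align*}
I={}&-\int\rho\,U\cdot(\p_tv+u\cdot\nabla v+\nabla G)-\int\chi Z\cdot(\p_tb+u\cdot\nabla b)+\int\big(B\cdot(B\cdot\nabla v)+u\cdot(B\cdot\nabla b)\big)\\
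&+\int S:\nabla v-\int\nabla v:dR-\int\nabla b:dR',\\
J={}&-\sigma\int\chi\,(\p_t+u\cdot\nabla)\dive\xi-\sigma\int n\cdot(n\cdot\nabla v)\,d\VV .
\end{align*}

\subsection{Interior estimates}
The residuals
\[
f_1=D_tv-b\cdot\nabla b+\nabla(P+G),\qquad f_2=D_tb-b\cdot\nabla v
\]
are $C^1$ and vanish in $\Omega_t$. Thus $|f_i|\le C(1-\bc)\omega$, and
\begin{equation}\label{res}
\int\chi\,(|f_1|^2+|f_2|^2)\le CW .
\end{equation}
On $\{\chi=1\}$ we have the algebraic identity
\[
B\cdot(B\cdot\nabla v)+u\cdot(B\cdot\nabla b)-U\cdot(b\cdot\nabla b)-Z\cdot(b\cdot\nabla v)
=Z\cdot(Z\cdot\nabla v)+U\cdot(Z\cdot\nabla b)+B\cdot\nabla(v\cdot b).
\]
The last term has integral zero, by \eqref{mass} and $B=\chi B$. This is why the jump of the magnetic field produces no boundary term. Writing $\p_t+u\cdot\nabla=D_t+U\cdot\nabla$, we obtain
\begin{align*}
I={}&\int\chi\,U\cdot\nabla P-\int\rho\,U\cdot(U\cdot\nabla v)+\int\chi\big(Z\cdot(Z\cdot\nabla v)+U\cdot(Z\cdot\nabla b)-Z\cdot(U\cdot\nabla b)\big)\\
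&-\int\chi(U\cdot f_1+Z\cdot f_2)-\delta\int(1-\chi)\,U\cdot(D_tv+\nabla G)+\int S:\nabla v-\int\nabla v:dR-\int\nabla b:dR' .
\end{align*}
The quadratic terms are $O(\KK)$, and the residual terms are $O(\KK+W)$ by \eqref{res}. The gas term is at most $\KK+C\delta$. The viscous term is at most $\int|S|^2/4\mu+C\mu$, and the defect terms are $O(\DD)$. Therefore
\begin{equation}\label{I}
I\le\int\chi\,U\cdot\nabla P+\int\frac{|S|^2}{4\mu}+C(E+\mu+\delta).
\end{equation}

\subsection{Boundary estimates and cancellation structure}
The field $D_t\xi-\xi\cdot\nabla v$ belongs to $C^1_c(\OO)$. Lemma \ref{geometric} and \eqref{compat} give
\begin{equation}\label{J}
\begin{aligned}
J&=-\sigma\int\chi\,U\cdot\nabla\dive\xi-\sigma\int\big(n\cdot(D_t\xi-\xi\cdot\nabla v)+n\cdot(n\cdot\nabla v)\big)\,d\VV\\
&\le-\sigma\int\chi\,U\cdot\nabla\dive\xi+C\sigma\TT .
\end{aligned}
\end{equation}
The linear terms in \eqref{I} and \eqref{J} add up to
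\[
\int\chi\,U\cdot\nabla\Pi+(\bs-\sigma)\int\chi\,U\cdot\nabla\dive\xi\ \le\ \int\chi\,U\cdot\nabla\Pi+\KK+C(\sigma-\bs)^2 .
\]
The function $\bc$ is transported by $v$. Subtracting its transport identity from that of $\chi$ gives, for every Lipschitz $\psi$,
\begin{equation}\label{key}
\int(\chi-\bc)\psi\Big|_0^t=\int_0^t\!\!\int(\chi-\bc)D_t\psi+\int_0^t\!\!\int\chi\,U\cdot\nabla\psi .
\end{equation}
We take $\psi=\Pi$. This function is $C^2$, and it vanishes on $\Gamma_t$ because $\dive\xi=\kappa$ there. Since $\Gamma_t$ moves with $v$, the function $D_t\Pi$ also vanishes on $\Gamma_t$. Hence $|\Pi|+|D_t\Pi|\le C\omega$, and
\[
\int_0^t\!\!\int\chi\,U\cdot\nabla\Pi\le\int(\chi-\bc)\Pi\,(t)+CW(0)+C\int_0^tW .
\]
Inserting these bounds into \eqref{IJ} proves Proposition \ref{master}.\qed

\section{Control of the pressure term}\label{sect pressure}
We now prove Theorem \ref{main energy}. In each case we bound $\int(\bc-\chi)\Pi$ from below.

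Note that $W=\int(\chi-\bc)\vartheta$, where $\vartheta=\omega\operatorname{sgn}s$ is Lipschitz in $(t,x)$. In particular, $W$ is continuous in $t$. Note also that $E\in L^\infty(0,T)$, by \eqref{energy}.

\subsection{Positive pressure: case (i)}
Here $\Pi=P$, and we allow constants to depend on $c_0$. Condition \eqref{pos} implies \eqref{RT}. So there is $r_1\in(0,r_0)$ such that $P\le-c_0s/2$ for $0\le s\le r_1$. Let $\theta(s)$ be a cutoff equal to $1$ for $s\le r_1/2$ and to $0$ for $s\ge r_1$. We replace the extension of $P$ by $\theta P-(1-\theta)$. This does not change $P$ in $\Omega_t$, and it gives $P\le-c\,\omega$ outside $\Omega_t$.

Since $\bc-\chi\geq0$ in $\Omega_t$ and $\bc-\chi\le0$ outside, we get
\[
\int(\bc-\chi)\Pi\ge cW .
\]
Now \eqref{mast} and Gr\"onwall's inequality give \eqref{stab}.

\subsection{The Rayleigh--Taylor sign condition: case (iii)}
Constants may again depend on $c_0$, but not on $\sigma$. For small $\sigma$ we have $-\p_\nu\Pi\ge c_0-C\sigma\ge c_0/2$ on $\Gamma_t$. Hence there is $r_1>0$ such that $-\Pi/s\ge c_0/4$ for $0<|s|\le r_1$. By \eqref{far},
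\[
\int(\bc-\chi)\Pi\ge\frac{c_0}4W-CM_{r_1}\ge\frac{c_0}4W-CW^{1/d}(\TT+W).
\]
Choose $c_1>0$ so small that $W\le c_1\sigma^d$ implies $CW^{1/d}\le\min(\sigma/2,c_0/8)$. At all times when $W\le c_1\sigma^d$, we then have
\[
\HH+\int(\bc-\chi)\Pi\ge\frac12\HH+\frac{c_0}8W .
\]
Suppose that $W\le c_1\sigma^d$ on $[0,t_*]$. Then \eqref{mast} and Gr\"onwall's inequality give \eqref{stab} on $[0,t_*]$, with a constant $C_*\geq1$ independent of $t_*$ and $\sigma$. By continuity, $W\le C_*A$ on all of $[0,t_*]$.

Take $c\le c_1/(2C_*)$. If $A\le c\sigma^d$, then $W(0)\le c_1\sigma^d/2$, and the last bound gives $W\le c_1\sigma^d/2$ on $[0,t_*]$. A continuity argument shows that we may take $t_*=T$.

\subsection{Control via surface tension: case (ii)}
Define the weak distance
\[
N(t)=\sup\Big\{\int(\chi-\bc)\psi:\ \|\psi\|_{W^{1,\infty}(\OO)}\le1\Big\}.
\]
If the interface is the graph of a small function $h$ over $\Gamma_t$, then $W\approx\|h\|_{L^2}^2$ and $\TT\approx\|\nabla h\|_{L^2}^2$, while $N$ is a negative norm of $h$. The next proposition shows that the usual interpolation between these quantities holds for arbitrary sets.

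\begin{prop}\label{interp}
For every $\eps>0$ there is $C_\eps$ such that, whenever \eqref{compat} holds,
\[
W\le\eps\TT+C_\eps N^2 .
\]
\end{prop}
\begin{proof}
Fix $t$ and write $\Gamma=\Gamma_t$. Let $r<r_0/2$ be small. We use normal coordinates $(y,s)\in\Gamma\times(-2r,2r)$. In these coordinates $dx=j\,dy\,ds$, where $j\in C^1$ and $1/2\le j\le2$. Let $0\le\phi(s)\le1$ be a cutoff supported in $(-2r,2r)$ and equal to $1$ on $[-r,r]$. Define the height
\[
h(y)=\int(\chi-\bc)(y,s)\,\phi(s)\,ds,\qquad|h|\le4r .
\]
Testing with $g(y)\phi(s)/j$ in the definition of $N$ gives
\begin{equation}\label{hweak}
\Big|\int_\Gamma hg\Big|\le C_rN\|g\|_{W^{1,\infty}(\Gamma)} .
\end{equation}

\emph{Step 1: reduction to the height.} By \eqref{compat}, $\chi\in BV(\OO)$. Call $y\in\Gamma$ good if $\chi(y,\cdot)$ agrees almost everywhere on $(-2r,2r)$ with a nonincreasing function. For good $y$ we have $\chi(y,\cdot)=1_{\{s<\ell\}}$ for some $\ell\in[-2r,2r]$. Therefore
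\[
\int_{-r}^r|\chi-\bc|\,|s|\,ds=\tfrac12\min(|\ell|,r)^2\le\tfrac12h(y)^2 .
\]
For the other $y$ this integral is at most $r^2$, and $\chi(y,\cdot)$ has an upward jump. By the slicing theorem for $BV$ functions \cite[Section 3.11]{AFP}, the area of the set of such $y$ is at most the mass of the positive part of the measure $\p_s\chi$. For $0\le g\le1$ compactly supported in the collar, \eqref{compat} gives
\[
-\iint\chi\,\p_sg\,dy\,ds=-\int\chi\dive\Big(\frac gj\nabla s\Big)=-\int\frac gj\,n\cdot\nabla s\,d\VV\le2\,\VV\{n\cdot\nabla s<0\}\le2\TT .
\]
The last inequality holds because $n\cdot\nabla s<0$ implies $1-n\cdot\xi\ge1$. We conclude that
\begin{equation}\label{step1}
W\le\|h\|_{L^2(\Gamma)}^2+4r^2\TT+r_0M_r .
\end{equation}

\emph{Step 2: the gradient of the height.} Let $\varphi$ be a $C^1$ tangent field on $\Gamma$. Put $\Phi=j^{-1}\phi(s)\varphi^i(y)\p_{y^i}$. Then $\Phi\cdot\xi=0$ and $\dive\Phi=j^{-1}\phi\dive_\Gamma\varphi$. Since $\bc$ does not depend on $y$, we have $\int\bc\dive\Phi=0$. Hence, by \eqref{compat} and \eqref{tilt},
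\[
\Big|\int_\Gamma h\dive_\Gamma\varphi\Big|=\Big|\int\Phi\cdot(n-\xi)\,d\VV\Big|\le C\TT^{1/2}\Big(\int\phi^2|\varphi|^2\,d\VV\Big)^{1/2}.
\]
In the last integral we write $1=(1-n\cdot\xi)+n\cdot\xi$ and use \eqref{compat} again. Because $|\varphi|^2$ is constant along $\xi$,
\[
\int\phi^2|\varphi|^2\,d\VV\le\|\varphi\|_{L^\infty}^2\TT+\int\chi\,|\varphi|^2\dive(\phi^2\xi)\le\|\varphi\|_{L^\infty}^2\TT+C_r\|\varphi\|_{L^2(\Gamma)}^2 .
\]
Therefore
\begin{equation}\label{step2}
\Big|\int_\Gamma h\dive_\Gamma\varphi\Big|\le C_r\big(\TT^{1/2}\|\varphi\|_{L^2}+\TT\|\varphi\|_{L^\infty}\big).
\end{equation}

\emph{Step 3: interpolation on $\Gamma$.} The surfaces $\Gamma_t$ have uniformly bounded geometry. For $0<\tau\le1$, their heat semigroups satisfy the standard bounds
\[
\|\nabla e^{\tau\Delta}g\|_{L^p}\le C\tau^{-1/2}\|g\|_{L^p}\quad(p=2,\infty),\qquad\|e^{\tau\Delta}g\|_{W^{1,\infty}}\le C_\tau\|g\|_{L^2}.
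\]
For $0<\tau_0<\tau$, let $\varphi=\int_{\tau_0}^\tau\nabla e^{\tau'\Delta}h\,d\tau'$. Then
\[
\dive_\Gamma\varphi=e^{\tau\Delta}h-e^{\tau_0\Delta}h,\qquad\|\varphi\|_{L^p}\le C\tau^{1/2}\|h\|_{L^p}\quad(p=2,\infty).
\]
Apply \eqref{step2} and let $\tau_0\to0$. This gives
\[
\|h\|_{L^2}^2\le\|e^{\tau\Delta/2}h\|_{L^2}^2+C_r\tau^{1/2}\big(\TT^{1/2}\|h\|_{L^2}+\TT\big).
\]
By \eqref{hweak} and duality, $\|e^{\tau\Delta/2}h\|_{L^2}\le C_{r,\tau}N$. Young's inequality now yields
\begin{equation}\label{step3}
\|h\|_{L^2}^2\le C_{r,\tau}N^2+C_r\tau^{1/2}\TT .
\end{equation}

\emph{Step 4: choice of the parameters.} Choose $r$ with $4r^2\le\eps/6$. Then choose $\tau$ so that $C_r\tau^{1/2}\le\eps/6$ in \eqref{step3}. We have $W=\int(\chi-\bc)\vartheta\le CN$. So by \eqref{far} there is $N_0>0$ such that $N\le N_0$ implies
\[
r_0M_r\le\frac\eps6\TT+\frac12W .
\]
For $N\le N_0$ the claim follows from \eqref{step1} and \eqref{step3}. For $N>N_0$ we simply use $W\le r_0|\OO|\le C_\eps N^2$.
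\end{proof}

To estimate $N$, fix $t$ and a function $\psi_t$ with $\|\psi_t\|_{W^{1,\infty}}\le1$. Let $\psi$ solve $D_t\psi=0$ with $\psi(t)=\psi_t$. Its $W^{1,\infty}$ norm is at most $C$ on $[0,t]$. By \eqref{key},
\[
N(t)\le CN(0)+C\int_0^t\KK^{1/2}.
\]
Lemma \ref{sobolev} gives $N(0)^2\le CW(0)$. Hence
\begin{equation}\label{N}
N(t)^2\le CA+C\int_0^t\HH .
\end{equation}

We have $\int(\bc-\chi)\Pi\ge-C_1W$ for some $C_1$. Proposition \ref{interp}, with $\eps=\sigma/(2C_1+2)$, gives
\[
(C_1+1)W\le\tfrac12\HH+C_\sigma N^2 .
\]
Adding this to \eqref{mast} and using \eqref{N}, we find
\[
\frac12\HH(t)+W(t)+\int_0^t\!\!\int\frac{|S|^2}{4\mu}\le C_\sigma A+C_\sigma\int_0^tE .
\]
Gr\"onwall's inequality gives \eqref{stab}. This completes the proof of Theorem \ref{main energy}.\qed

\section{The zero surface tension limit}
\subsection{Convergence and uniqueness}
For the data of Theorem \ref{main converge} we have $W(0)=\TT(0)=0$, and
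\[
\KK(0)=\frac\delta2\int(1-\bc)|u_0-v|^2\le C\delta .
\]
Thus $A\le C(\sigma^2+\mu+\delta)$. Estimate \eqref{rate} follows from Theorem \ref{main energy}(i) and Lemma \ref{sobolev}.

In Corollary \ref{unique} we have $A=0$. So $E=0$ almost everywhere, by case (i) or case (ii).\qed

\subsection{Failure of stability by cavitation}
We prove Theorem \ref{sharp}. The mechanism is Rayleigh's radial cavity \cite{Ray}. Cavitation is also known to cause non-uniqueness in elastodynamics \cite{PS}. Let $r=|x|$, $\OO=\{r<2\}$ and $\Omega_t=\{r<1\}$. We use two families of steady solutions.
\begin{enumerate}
\item For $d=2,3$, take $v=b=0$, $G=(r^2-\frac34)^2$ and $P=\sigma(d-1)+G(1)-G(r)$.
\item For $d=2$, take $G=0$, $v=\alpha(r)e_\theta$, $b=\beta(r)e_\theta$ and $P=\sigma+\int_r^1(\beta^2-\alpha^2)\frac{dy}y$. Here $\alpha,\beta\in C_c^\infty((0,2))$ satisfy $\beta(1)^2>\alpha(1)^2$ and $\int_0^1(\alpha^2-\beta^2)\frac{dy}y>0$.
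\end{enumerate}
Both families satisfy \eqref{RT} uniformly in $\sigma$. In both, $P(0)=\sigma(d-1)-p$ with a constant $p>0$.

We open a cavity of radius $\ell(t)$, by moving the particle at radius $y\in(0,1)$ to $r=(y^d+\ell^d)^{1/d}$. The radial velocity is then $\dot\ell\,(\ell/r)^{d-1}$. In the second family we also set $u_\theta=y\alpha(y)/r$ and $B=(r\beta(y)/y)e_\theta$. The divergence constraints, the induction equation and the angular momentum equation hold by construction. The radial momentum equation and the boundary condition on the outer sphere define the pressure.

It remains to satisfy the pressure condition on the inner sphere. The total energy is $\frac12m(\ell)\dot\ell^2+F_\sigma(\ell)$, where, with $\ell_1=(1+\ell^d)^{1/d}$,
\[
m(\ell)=|\Sp|\,\ell^{2d-2}\int_\ell^{\ell_1}r^{1-d}\,dr,\qquad F_\sigma(\ell)=F_0(\ell)+\sigma|\Sp|(\ell^{d-1}+\ell_1^{d-1}).
\]
In the two families, respectively,
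\[
F_0=\int_{\{\ell<r<\ell_1\}}G,\qquad F_0=\pi\int_0^1\Big(\frac{\alpha^2y^2}{y^2+\ell^2}+\frac{\beta^2(y^2+\ell^2)}{y^2}\Big)y\,dy .
\]
The time derivative of the energy equals the pressure mismatch on the inner sphere times $|\Sp|\ell^{d-1}\dot\ell$. Hence we obtain a classical solution of \eqref{MHD}--\eqref{BC} whenever $\ell>0$ solves
\begin{equation}\label{RP}
m(\ell)\ddot\ell+\tfrac12m'(\ell)\dot\ell^2+F_\sigma'(\ell)=0 .
\end{equation}

In both families $F_0'(\ell)=-(p+o(1))|\Sp|\ell^{d-1}$ as $\ell\to0$. So there are $\ell_*\in(0,\frac12)$ and $C_2$, independent of small $\sigma$, such that for $C_2\sigma\le\ell\le\ell_*$ and $\ell>0$,
\[
-C\ell^{d-1}\le F_\sigma'(\ell)\le-c\,\ell^{d-1},\qquad c\,\ell^d\le m(\ell)\le C\ell^d\log(2/\ell).
\]

Let $\sigma>0$, and solve \eqref{RP} from rest at $\ell_0=C_2\sigma$. Then $\ell$ increases. While $\ell\le\ell_*$, conservation of energy gives
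\begin{equation}\label{speed}
c\,\frac{1-(\ell_0/\ell)^d}{\log(2/\ell)}\le\dot\ell^2\le C .
\end{equation}
By the upper bound, $\ell\le\ell_*$ on an interval $[0,T]$ independent of small $\sigma$. By the lower bound, a radius $L\in[2\ell_0,\ell_*]$ is reached in time at most $CL\sqrt{\log(2/L)}$. Thus $\ell(T)\ge c>0$ for all small $\sigma$, and
\[
E(T)\ge W(T)\ge c\,\ell(T)^d .
\]
At $t=0$ we have $W\le C\ell_0^d$, $\TT\le C\ell_0^{d-1}$ and $\KK\le C\ell_0^4$. Hence $E(0)\le C\sigma^d$, which proves (b).

For $\sigma=0$, define $\ell(t)$ by
\[
t=\int_0^{\ell(t)}\Big(\frac{m(z)}{2(F_0(0)-F_0(z))}\Big)^{1/2}dz .
\]
The integral converges, since its integrand is $O(\sqrt{\log(2/z)})$. The function $\ell$ is positive and solves \eqref{RP} for $t>0$, and the energy equals that of the steady solution. As $t\to0$, the triple $(\chi,\chi u,B)$ converges in $L^2$ to the steady data. The identities of Definition \ref{def weak} hold between any two positive times, so they hold from $t=0$ as well. This proves (a).

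The product of the second family with $\T$ gives (a) for $d=3$ with $G=0$.\qed

\appendix
\section{Appendix: Global existence of finite-energy solutions}
We prove Theorem \ref{exist} by a Galerkin scheme, in the spirit of \cite{Lions,Abels}.

\subsection{The approximate solutions}
Consider the separable space of $C^2$ divergence-free fields on $\overline\OO$ that are tangent to $\p\OO$. Let $X_k$ be an increasing sequence of finite-dimensional subspaces with dense union. Let $\delta_k=\max(\delta,1/k)$.

Given $u\in C_tX_k$ with flow $\Psi$, put
\[
\chi=\chi_0\circ\Psi^{-1},\qquad B=(B_0\cdot\nabla\Psi)\circ\Psi^{-1},\qquad\rho=\chi+\delta_k(1-\chi),\qquad S=\mu(\chi)(\nabla u+\nabla u^\top).
\]
Let $\VV$ be the varifold of the reduced boundary of $\{\chi=1\}$. Then \eqref{compat}, \eqref{mass} and \eqref{ind} hold, with $R'=0$.

We impose \eqref{mom} with $R=0$ for test fields with values in $X_k$. As $u(0)$ we take the projection of $u_0$ onto $X_k$ in $L^2(\rho(0)\,dx)$. After the change of variables $x=\Psi(y)$, these conditions and $\p_t\Psi=u\circ\Psi$ form an ordinary differential equation for $(\Psi,u)\in C^1\times X_k$. Its right side is locally Lipschitz once the basis fields are extended beyond $\overline\OO$. Its mass matrix is invertible because $\rho\ge\delta_k$. So there is a local solution.

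Transport by $u$ gives
\[
\frac d{dt}\int\frac{|B|^2}2=\int B\otimes B:\nabla u,\qquad\frac d{dt}\int d\VV=\int(I-n\otimes n):\nabla u\,d\VV .
\]
Taking $\varphi=u$ in \eqref{mom} therefore gives \eqref{energy} with $\DD=0$. Hence $u$ stays bounded in $X_k$, and the solution is global. We denote it by $(\chi_k,u_k,B_k)$.

\subsection{Passage to the limit}
We work on bounded time intervals and pass to a diagonal subsequence. Since $\sigma>0$, the sequence $\chi_k$ is bounded in $L^\infty_tBV$. By \eqref{mass}, it is uniformly Lipschitz in time with values in the dual of $W^{1,\infty}$. By the Aubin--Lions--Simon lemma, $\chi_k\to\chi$ in $C_tL^1$, and $\chi$ is an indicator function.

By \eqref{energy}, we may assume that $\VV_k$, $S_k$ and $w_k=(\sqrt{\rho_k}\,u_k,B_k)$ converge weak-$*$ to $\VV$, $S$ and $(w',B)$. Set $u=w'/\sqrt\rho$ where $\rho>0$, and $u=0$ elsewhere. The strong convergence of $\chi_k$ gives $B=\chi B$, $\chi_ku_k\rightharpoonup\chi u$ and $\rho_ku_k\rightharpoonup\rho u$. If $\delta>0$, it also gives $u_k\rightharpoonup u$.

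Let $w=(\sqrt\rho\,u,B)$, and define
\[
\mathcal M=\lim w_k\otimes w_k-w\otimes w,
\]
where the limit is weak-$*$ in $L^\infty_t$ with values in measures on $\overline\OO$. Since $w=1_{\{\rho>0\}}(w',B)$, the measure $\mathcal M$ is positive semidefinite. In terms of its $d\times d$ blocks, put
\[
R=\mathcal M^{11}-\mathcal M^{22},\qquad R'=\mathcal M^{21}-\mathcal M^{12},\qquad\DD=\tfrac12\operatorname{tr}\mathcal M(\overline\OO).
\]
By positivity, $R$ and $R'$ have total variation at most $2\DD$. Moreover, $B_k\otimes u_k=B_k\otimes\sqrt{\rho_k}\,u_k$, because $\rho_k=1$ where $B_k\neq0$.

Every term in \eqref{compat}--\eqref{mom} now passes to the limit after integration against a test function of time. The same is true of \eqref{energy}, using lower semicontinuity for the dissipation. Density of $\bigcup X_k$ gives \eqref{mom} for all admissible $\varphi$.

If $\delta,\mu(0),\mu(1)>0$, Korn's inequality bounds $u_k$ in $L^2_tH^1$. The strong convergence of $\chi_k$ then identifies $S=\mu(\chi)(\nabla u+\nabla u^\top)$.\qed

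\end{document}
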